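\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\Cs}{\mathcal C_s}
\newcommand{\LL}{\mathcal L}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Exact multiplicity for a critical fractional equation]
{Exact multiplicity for a critical fractional equation with concave-convex power nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the solutions of
$$
(P_{\lambda})=\left\{
\begin{array}{ll}
\Ds u=\lambda u^{q}+u^{p},\quad u>0 & \mbox{in } \Omega,\\
u=0 & \mbox{in } \RR^n\setminus\Omega,
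\end{array}\right.
$$
where $0<s<1$, $n>2s$ and $0<q\le 1<p\le\frac{n+2s}{n-2s}$. For $q<1$ and critical $p$, Barrios, Colorado, Servadei and Soria found at least two solutions below a threshold $\Lambda$ and at least one at $\lambda=\Lambda$. We prove that in a ball these numbers are exact, for every $s$, $n$, $p$, $q<1$ and $\lambda$ in the above range, and that the solution at the threshold is unique in every smooth bounded domain. For $q=1$ the method gives uniqueness in the ball for the fractional Brezis--Nirenberg and Lane--Emden problems, with no assumption on the energy or on the Morse index.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}
Much of the existence theory for semilinear elliptic equations has by now been carried over to the fractional Laplacian, since variational and comparison methods adapt well to nonlocal diffusion. Far less is known about the exact number of solutions. For the Laplacian in a ball this number is found by means of ordinary differential equations, whereas a nonlocal equation remains nonlocal when it is restricted to radial functions.

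This paper deals with the concave-convex problem
$$
(P_{\lambda})=\left\{
\begin{array}{ll}
\Ds u=\lambda u^q+u^{p} & \mbox{ in } \Omega,\\
u>0 & \mbox{ in } \Omega,\\
u=0 & \mbox{ in } \RR^n\setminus \Omega,
\end{array}\right.
$$
where $\Omega\subset\RR^n$ is a smooth bounded domain, most often the unit ball $B$, and where throughout
\begin{equation}\label{H}
0<s<1,\qquad n>2s,\qquad \lambda\ge0,\qquad 0<q\le1<p\le 2^*_s-1=\frac{n+2s}{n-2s}.
\end{equation}
The operator
$$
\Ds u(x)=c_{n,s}\,{\rm P.V.}\int_{\RR^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy
$$
is normalized to have symbol $|\xi|^{2s}$. Another normalization only rescales $u$ and $\lambda$. For $q<1$ we set
$$
\Lambda:=\sup\{\lambda>0:\ (P_\lambda)\mbox{ has a solution}\}.
$$

For $s=1$ and $q<1$ the problem is that of Ambrosetti, Brezis and Cerami \cite{ABC}. In a ball it has exactly two solutions for $0<\lambda<\Lambda$; this was proved by Tang \cite{Tang}, after partial results in \cite{APY,OS}. For $s=q=1$, uniqueness in a ball goes back to \cite{KL,Sri,ZhangL}.

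For $0<s<1$, $q<1$ and $p=2^*_s-1$, Barrios, Colorado, Servadei and Soria \cite[Theorem 1.1]{BCSS} proved that $0<\Lambda<\infty$, and that $(P_\lambda)$ has at least two solutions if $0<\lambda<\Lambda$ and at least one if $\lambda=\Lambda$. Later work, such as \cite{FI} and the extension to the fractional $p$-Laplacian in \cite{ZhangW}, also gives lower bounds for the number of solutions. We know of no earlier upper bound for this problem.

The available uniqueness theorems concern $q=1$. Dieb, Ianni and Salda\~na \cite{DIS} treat $p$ close to $1$, and subcritical $p$ with $s$ close to $1$. Fall and Weth \cite{FW1,FW2} prove uniqueness for the subcritical Lane--Emden problem ($\lambda=0$) in an interval. In a ball of any dimension they prove uniqueness among solutions of Morse index one, for subcritical $p$ and a nonpositive linear term; see also \cite{DP}. Very recently De Marchis, Ianni and Salda\~na \cite{DMIS} obtained uniqueness among all solutions for $\lambda=0$ and $p$ slightly below $2^*_s-1$, in a class of symmetric domains containing the ball, and conjectured that it holds for every subcritical $p$. For equations in the whole space we refer to \cite{FL,FLS} and, on the line, to \cite{JZZ}.

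Our main result, proved in Section~\ref{sec:concave}, describes all the solutions in the ball in the concave case.

\begin{theorem}\label{th:main}
Assume \eqref{H}, $0<q<1$ and $\Omega=B$. Then $0<\Lambda<\infty$ and problem $(P_\lambda)$
\begin{enumerate}
\item has no solution for $\lambda>\Lambda$;
\item has exactly one solution $u_\Lambda$ for $\lambda=\Lambda$;
\item has exactly two solutions $u_\lambda<v_\lambda$ for every $0<\lambda<\Lambda$.
\end{enumerate}
The solutions in $(3)$ are nondegenerate and have Morse index $0$ and $1$ respectively. They depend smoothly on $\lambda$, and both converge uniformly to $u_\Lambda$ as $\lambda\nearrow\Lambda$.
\end{theorem}

Uniqueness at the threshold does not need any symmetry.

\begin{theorem}\label{th:extremal}
Assume \eqref{H} and $0<q<1$, and let $\Omega$ be any smooth bounded domain. Then $(P_\Lambda)$ has at most one solution. In particular, for $p=2^*_s-1$ the solution of $(P_\Lambda)$ found in \cite{BCSS} is the only one.
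\end{theorem}

Section~\ref{sec:linear} is about the endpoint $q=1$. Let $\lambda_1$ be the first Dirichlet eigenvalue of $\Ds$.

\begin{theorem}\label{th:linear}
Assume \eqref{H}, $q=1$, $\Omega=B$ and $0\le\lambda<\lambda_1$. Then $(P_\lambda)$ has at most one solution. When it exists, it is nondegenerate and has Morse index $1$.
\end{theorem}

Here a solution exists if $p<2^*_s-1$, by constrained minimization, and also if $p=2^*_s-1$, $n\ge4s$ and $\lambda>0$, by \cite{SV}. Thus Theorem~\ref{th:linear} gives uniqueness for the fractional Brezis--Nirenberg problem in the ball. For $\lambda=0$ it proves the conjecture of \cite{DMIS} in the case of the ball.

\subsection{Variational formulation and linearization}\label{sec:setting}
Let $X_0^s(\Omega)$ be the space of functions in $H^s(\RR^n)$ that vanish outside $\Omega$. For $u,v\in H^s(\RR^n)$ we write
$$
\langle u,v\rangle=\int_{\RR^n}(-\Delta)^{s/2}u\,(-\Delta)^{s/2}v\,dx,\qquad \|u\|^2=\langle u,u\rangle,
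$$
and we put $f(t)=f_\lambda(t)=\lambda t^q+t^p$.

\begin{definition}
A solution of $(P_\lambda)$ is a function $u\in X^s_0(\Omega)$, positive in $\Omega$, such that $\langle u,\eta\rangle=\int_\Omega f(u)\eta\,dx$ for all $\eta\in X_0^s(\Omega)$.
\end{definition}

Let $\delta(x)={\rm dist}(x,\partial\Omega)$. We denote by $\Cs$ the Banach space of functions $w$ that vanish outside $\Omega$ and satisfy $w/\delta^s\in C(\overline\Omega)$, and by $\Cs^+$ the open cone in which $\min w/\delta^s>0$. Let $G$ be the inverse of $\Ds$ on $X^s_0(\Omega)$, and let $\psi_1>0$ be the first Dirichlet eigenfunction, with $\max\psi_1=1$. The following known facts will be used freely.
\begin{itemize}
\item Every solution of $(P_\lambda)$ is bounded \cite[Proposition 2.2]{BCSS}.
\item $G$ is bounded from $L^\infty(\Omega)$ to $C^s(\RR^n)$ and compact from $L^\infty(\Omega)$ to $\Cs$ \cite[Proposition 1.1 and Theorem 1.2]{RS}. If $g\ge0$ and $g\not\equiv0$, then $Gg\in\Cs^+$ by Hopf's lemma (see \cite[Lemma 3.2]{RS}).
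\item The interior H\"older and Schauder estimates hold, with the values of $w$ far away entering only through $\int|w|(1+|x|)^{-n-2s}dx$ \cite[Section 2]{RS}.
\end{itemize}
In particular every solution belongs to $\Cs^+\cap C^\infty(\Omega)$.

Given a solution $u$, put $V=f'(u)$, so that $0<V\le C\delta^{-s}$ in $\Omega$. Keeping only the interaction between $\Omega$ and its complement in the Gagliardo seminorm gives Hardy's inequality
\begin{equation}\label{hardy}
\int_\Omega\delta^{-2s}\eta^2\,dx\le C\|\eta\|^2,\qquad \eta\in X_0^s(\Omega).
\end{equation}
Hence $\int V\eta^2\le C\|\eta\|\,\|\eta\|_{L^2}$, and $X^s_0(\Omega)$ embeds compactly in $L^2(V dx)$. The problem
\begin{equation}\label{eigen}
\Ds\varphi=\nu V\varphi\ \mbox{ in }\Omega,\qquad\varphi\in X^s_0(\Omega),
\end{equation}
therefore has eigenvalues $0<\nu_1(u)<\nu_2(u)\le\cdots$, and the first eigenfunction $\varphi_1$ is positive. The \emph{Morse index} of $u$ is the number of eigenvalues smaller than $1$, and $u$ is \emph{nondegenerate} if $1$ is not an eigenvalue.

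All the eigenfunctions lie in $\Cs$, and so they are smooth in $\Omega$. Indeed, $I-\nu G(V\cdot)$ is Fredholm of index zero on $\Cs$, and its kernel is contained in the eigenspace of $\nu$. Each eigenfunction $\varphi$ gives a nonzero functional $w\mapsto\int V\varphi w$ that vanishes on the range. Comparing dimensions, the kernel is the whole eigenspace.

Theorems~\ref{th:main} and \ref{th:linear} both rest on the next statement, to which Section~\ref{sec:linearized} is devoted.

\begin{theorem}\label{th:key}
Assume \eqref{H} and $\Omega=B$. Then every solution $u$ of $(P_\lambda)$ is radial, and
\begin{itemize}
\item[a)] $u^{-\frac{p-1}{2s}}$ is a convex function of $|x|^2$;
\item[b)] $\nu_2(u)>1$.
\end{itemize}
\end{theorem}

The idea is to work in the variable $\rho=|x|^2$. Translations and special conformal transformations give first order operators in $\rho$ which intertwine the radial fractional Laplacians of dimensions $n$ and $n+2$. In dimension $n+2$ the linearized operator has a maximum principle, because $-du/d\rho$ is a positive solution. This leads to a). If b) failed, the linearized equation would have, in some ball $B_R$ with $R\le1$, a radial solution $\varphi$ with one change of sign. We add to $\varphi$ the least multiple of $u$ that makes it nonnegative, cut the sum off at a contact point, and apply one of the first order operators. Part a) allows us to choose the operator so that the result is a supersolution, and this gives a contradiction.

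Several tools come from earlier work. The shift of dimension is Bochner's relation, used for the fractional Laplacian in \cite{DKK}. Counting nodal domains of the extension of \cite{CS} is the method of \cite{BK,FL,FLS,FW2}. The oscillation theorems of \cite{FLS,FW2} require a monotone potential, and $f'(u)$ need not be monotone when $q<1$, so we use a different deformation. The proof of a) was suggested by the theory of stochastically monotone jump processes and its matrix analogue \cite{ABH}. The passage from nondegeneracy to an exact count follows the continuation scheme of \cite{CR,OS}.

\section{The linearized problem in the ball, $0<q\le1$}\label{sec:linearized}
In this section $\Omega=B$, $u$ is a fixed solution of $(P_\lambda)$ and $V=f'(u)$. We set
$$
\gamma=\frac{n-2s}{2},\qquad\beta=\frac{2s}{p-1},
$$
so that $p\le2^*_s-1$ means $\beta\ge\gamma$. We also set
\begin{align*}
m(t)&=tf'(t)-f(t)=(p-1)t^p-(1-q)\lambda t^q,\\
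S(t)&=2sf(t)-\beta m(t)=\big(2s+\beta(1-q)\big)\lambda t^q.
\end{align*}
Since $t^2f''(t)=p(p-1)t^p-q(1-q)\lambda t^q$, we have
\begin{equation}\label{mf}
m(t_0)>0\quad\Longrightarrow\quad m(t)>0\ \mbox{ and }\ f''(t)>0\quad\mbox{for all }t\ge t_0.
\end{equation}

The first lemma is the usual consequence of the moving plane method. We indicate why it does not matter that $f$ may fail to be Lipschitz at $0$.

\begin{lemma}\label{lem:sym}
The solution $u$ is radial and radially nonincreasing.
\end{lemma}
\begin{proof}
For $0<t<1$ let $H_t=\{x_1>t\}$, let $x^t$ be the reflection of $x$ in $\partial H_t$, and put $w_t(x)=u(x^t)-u(x)$ and $D_t=\{x\in H_t:w_t(x)<0\}\subset B$. As $a^q-b^q\le a^{q-1}(a-b)$ for $0\le b<a$, we have $-\Ds w_t\le C\delta^{-s}|w_t|$ in $D_t$. Let $\eta=|w_t|{\bf 1}_{D_t}$. The antisymmetry of $w_t$ gives $\|\eta\|^2\le-\langle w_t,\eta\rangle$, see \cite{JW}. By \eqref{hardy} and the Sobolev inequality,
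$$
\|\eta\|^2\le C\int_B\delta^{-s}\eta^2\,dx\le C\|\eta\|\,\|\eta\|_{L^2}\le C|D_t|^{s/n}\|\eta\|^2 .
$$
So $D_t$ is empty as soon as its measure is small, and in particular for $t$ near $1$. If $D_t$ is empty, then $w_t>0$ in $B\cap H_t$: since $w_t\not\equiv0$, at a zero the singular integral would give $\Ds w_t<0$, while the equation gives $\Ds w_t=0$. Hence $|D_{t'}|$ is small for $t'$ near $t$, and the plane can be moved to $t=0$. The same holds in every direction.
\end{proof}

\subsection{Radial functions and the shift of dimension}
From now on we identify a radial function with its profile in the variable $\rho=|x|^2$. A prime on a profile means $d/d\rho$. Smooth radial functions have profiles that are smooth up to $\rho=0$.

For an integer $N\ge1$, let $A_Nw$ be the profile of $\Ds[w(|x|^2)]$, computed in $\RR^N$. All our profiles are integrable, compactly supported and bounded near $0$. Then $A_Nw$ is continuous where $w$ is locally $C^{1,1}$, and smooth where $w$ is smooth. Its kernel is
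$$
K_N(\rho,\sigma)=\frac{c_{N,s}}2\,\sigma^{\frac N2-1}I(\rho,\sigma),\qquad
I(\rho,\sigma)=\int_{\mathbb S^{N-1}}\frac{d\omega}{|\sqrt\rho\,\omega-\sqrt\sigma\,e_1|^{N+2s}},
$$
that is, $A_Nw(\rho)={\rm P.V.}\int_0^\infty(w(\rho)-w(\sigma))K_N(\rho,\sigma)\,d\sigma$. At a point $\rho\ge0$ near which $w$ is smooth we clearly have
\begin{equation}\label{M}
w\ge0,\quad w\not\equiv0,\quad w(\rho)=0\quad\Longrightarrow\quad A_Nw(\rho)<0.
\end{equation}
Moreover,
\begin{equation}\label{K}
\rho\mapsto K_N(\rho,\sigma)\ \mbox{ is increasing on }[0,\sigma)\mbox{ and decreasing on }(\sigma,\infty).
\end{equation}
The first assertion holds because the spherical means of the subharmonic function $|x-\sqrt\sigma e_1|^{-N-2s}$ increase with the radius. The second follows from the first, since $I(\rho,\sigma)=\rho^{-N/2-s}I(\sigma/\rho,1)$.

Bochner's relation (see \cite{DKK}) states that, for a homogeneous harmonic polynomial $P$ of degree $\ell$ in $\RR^N$,
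\begin{equation}\label{bochner}
\Ds\big[P(x)w(|x|^2)\big]=P(x)\,(A_{N+2\ell}w)(|x|^2).
\end{equation}
For $a\in\RR$ we define
$$
T_aw=(\rho+a)w'+\gamma w .
$$

\begin{lemma}\label{lem:shift}
Let $w$ be integrable, compactly supported and smooth on $[0,b)$. Then, on $[0,b)$,
\begin{equation}\label{shift0}
A_{N+2}w(\rho)=A_Nw(\rho)+s\int_0^1t^{\frac N2-1}A_Nw(t\rho)\,dt .
\end{equation}
If $w$ is also absolutely continuous on $[0,\infty)$, then, on $[0,b)$,
\begin{equation}\label{shift1}
A_{n+2}(w')=(A_nw)',\qquad A_{n+2}(T_aw)=(T_a+2s)A_nw .
\end{equation}
\end{lemma}
\begin{proof}
Recall that $\Ds(x\cdot\nabla)=(x\cdot\nabla+2s)\Ds$ on compactly supported distributions, and that $x\cdot\nabla=2\rho\partial_\rho$ on radial functions. Take $P=x_j$ in \eqref{bochner}, differentiate with respect to $x_j$ and sum over $j$. This gives
\begin{equation}\label{div}
\Big(\rho\partial_\rho+\frac N2\Big)A_{N+2}w=\Big(\rho\partial_\rho+\frac N2+s\Big)A_Nw,
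\end{equation}
and \eqref{shift0} follows on multiplying by $\rho^{N/2-1}$ and integrating from $0$. The first identity in \eqref{shift1} follows from \eqref{bochner} and $\partial_j[w(|x|^2)]=2x_jw'(|x|^2)$. Finally, by the commutation rule, \eqref{div} and $\gamma+s=n/2$,
$$
A_{n+2}(\rho w'+\gamma w)=(\rho\partial_\rho+s+\gamma)A_{n+2}w=(\rho\partial_\rho+\gamma+2s)A_nw .
$$
Adding $a$ times the first identity in \eqref{shift1} gives the second.
\end{proof}

\begin{lemma}\label{lem:z}
The function $z=-u'$, extended by zero for $\rho\ge1$, is integrable and satisfies
\begin{equation}\label{z}
A_{n+2}z=Vz\quad\mbox{and}\quad z\ge c\,(1-\rho)^{s-1}\quad\mbox{on }[0,1),
\end{equation}
for some $c>0$.
\end{lemma}
\begin{proof}
The profile $u$ is continuous, nonincreasing and smooth on $[0,1)$. So it is absolutely continuous and $z\ge0$. The equation comes from \eqref{shift1}, and then \eqref{M} gives $z>0$ on $[0,1)$.

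To find the behavior at $\rho=1$, go back to the variable $x$ and put $u_d(x)=d^{-s}u((1-d)e_1+dx)$. Since $u\in\Cs^+$, we have $0\le u_d\le C(1+|x|)^s$, and $u_d\to c_0(1-x_1)_+^s$ locally uniformly as $d\searrow0$, with $c_0>0$. Also $\Ds u_d=d^sf(d^su_d)$ in $B$, and the functions $t\mapsto d^sf(d^st)$ are bounded in $C^k_{\rm loc}(0,\infty)$ for every $k$. By the interior estimates the convergence holds in $C^1$ near the origin. Thus $d^{1-s}\partial_1u((1-d)e_1)\to-sc_0$, which completes the proof.
\end{proof}

The next result is the form of the maximum principle that we need. Beyond the point $b$ it asks for a sign, but for no equation.

\begin{lemma}\label{lem:cut}
Let $0<b<1$. Let $w$ be continuous and compactly supported on $[0,\infty)$ and smooth in a neighborhood of $[0,b]$, with $w(b)=0$ and $w\ge0$ on $[b,\infty)$.
\begin{itemize}
\item[a)] If $(A_nw)'\ge Vw'$ on $[0,b)$, then $w'\ge0$ on $[0,b]$.
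\item[b)] Let $a>-b$. If $(T_a+2s)A_nw\ge V\,T_aw$ on $[0,b)$, and $T_aw\ge0$ at all points of $[0,b)$ where $\rho+a<0$, then $T_aw\ge0$ on $[0,b]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $(T,\widetilde T)$ stand for $(\partial_\rho,\partial_\rho)$ in case a) and for $(T_a,T_a+2s)$ in case b). The function $w_1=w{\bf 1}_{[0,b]}$ is Lipschitz, and on $[0,b)$
$$
A_nw_1=A_nw+k,\qquad k(\rho)=\int_b^\infty w(\sigma)K_n(\rho,\sigma)\,d\sigma .
$$
By \eqref{K}, $k\ge0$ and $k'\ge0$. Let $W=Tw_1$, which equals $Tw$ on $[0,b)$ and $0$ on $(b,\infty)$. By \eqref{shift1} and the hypothesis,
$$
A_{n+2}W\ge VW+\widetilde Tk\quad\mbox{on }[0,b).
$$
Suppose that $\min_{[0,b]}(Tw)/z=-t<0$. Since $w(b)=0$ and $w'(b)\ge0$, we have $Tw(b)\ge0$, so the minimum is attained at some $\bar\rho<b$. In case b) we must have $\bar\rho+a\ge0$. Thus $\widetilde Tk(\bar\rho)\ge0$ in both cases, and by \eqref{z}
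$$
A_{n+2}(W+tz)(\bar\rho)\ge V(\bar\rho)\,(W+tz)(\bar\rho)=0 .
$$
But $W+tz$ is nonnegative, and it is positive on $(b,1)$. This contradicts \eqref{M}.
\end{proof}

\subsection{Proof of statement a) of Theorem~\ref{th:key}}
Define on $[0,1)$
\begin{equation}\label{chi}
\chi=\frac{\beta u}{z}-\rho .
\end{equation}
If $U=u^{-1/\beta}$, then $\chi=U/U'-\rho$ and $\chi'=-UU''/(U')^2$. Statement a) is therefore equivalent to the following.

\begin{proposition}\label{prop:chi}
The function $\chi$ is nonincreasing on $[0,1)$.
\end{proposition}
\begin{proof}
For a bounded function $h$ that is locally $C^{1,1}$ near $\rho\in[0,1)$, let
$$
\LL h(\rho)=\big(A_{n+2}(zh)-hA_{n+2}z\big)(\rho)={\rm P.V.}\int_0^1\big(h(\rho)-h(\sigma)\big)z(\sigma)K_{n+2}(\rho,\sigma)\,d\sigma .
$$
From \eqref{K} we read off the following property.
\begin{itemize}
\item[$(*)$] If $h$ equals a constant $c$ on an open interval $J$, with $h\le c$ to the left of $J$ and $h\ge c$ to the right of $J$, then $\LL h$ is nonincreasing on $J$.
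\end{itemize}

By \eqref{z}, $\chi>-1$ on $[0,1)$ and $\chi(\rho)\to-1$ as $\rho\to1$. Lemma~\ref{lem:shift} gives
\begin{align*}
A_{n+2}(T_0u)&=V\,T_0u+2sf(u)-\gamma m(u),\\
A_{n+2}u&=Vu-m(u)+s\int_0^1t^{\frac n2-1}f(u(t\rho))\,dt .
\end{align*}
Since $z\chi=T_0u+(\beta-\gamma)u$, it follows that
\begin{equation}\label{Lchi}
\LL\chi=S(u)+(\beta-\gamma)\,s\int_0^1t^{\frac n2-1}f(u(t\rho))\,dt .
\end{equation}
The functions $S$ and $f$ are nondecreasing, $u$ is decreasing and $\beta\ge\gamma$. Hence $\LL\chi$ is nonincreasing on $[0,1)$.

Assume by contradiction that $\chi'(\rho_1)>0$ for some $\rho_1\in(0,1)$. By Sard's theorem $\chi$ has a regular value in $(-1,\chi(\rho_1))$. Let $b\in(\rho_1,1)$ be the last point at which this value is taken. Then $\chi\le\chi(b)$ on $[b,1)$, and $\chi'<0$ on $[b_0,b]$ for some $b_0\in(\rho_1,b)$. For $\varepsilon\ge0$ we split
$$
\chi=h_\varepsilon+\widetilde h_\varepsilon+\varepsilon\theta,\qquad
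h_\varepsilon(\rho)=\int_0^{\min\{\rho,b\}}(\chi'-\varepsilon)_+\,d\sigma,\qquad\theta(\rho)=\min\{\rho,b\}.
$$
The function $h_\varepsilon$ is $C^{1,1}$, nondecreasing, and constant on $[b_0,1)$. The function $\widetilde h_\varepsilon$ is nonincreasing on $[0,b]$, and $\widetilde h_\varepsilon\le\widetilde h_\varepsilon(b)$ on $[b,1)$. Let $C_0$ be a Lipschitz constant of the smooth function $\LL\theta$ on $[0,b_0]$. It does not depend on $\varepsilon$.

Let $\varepsilon>0$ be a regular value of $\chi'$ on $[0,b_0]$. The points where $\chi'=\varepsilon$ cut $(0,b_0)$ into finitely many open intervals $J$. If $\chi'<\varepsilon$ on $J$, then $(*)$ applies to $h_\varepsilon$, so $\LL h_\varepsilon$ is nonincreasing on $J$. If $\chi'>\varepsilon$ on $J$, then $(*)$ applies to $-\widetilde h_\varepsilon$, so
$$
\LL h_\varepsilon+\varepsilon\LL\theta=\LL\chi+\LL(-\widetilde h_\varepsilon)
$$
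is nonincreasing on $J$. Since $\LL h_\varepsilon$ is continuous on $[0,b_0]$, summing over the intervals gives
$$
\LL h_\varepsilon(b_0)-\LL h_\varepsilon(0)\le C_0\varepsilon .
$$
Now $h_\varepsilon$ attains its maximum at $b_0$, so $\LL h_\varepsilon(b_0)\ge0$. As $h_\varepsilon(0)=0$, we obtain
$$
\int_0^1h_\varepsilon(\sigma)z(\sigma)K_{n+2}(0,\sigma)\,d\sigma=-\LL h_\varepsilon(0)\le C_0\varepsilon .
$$
Let $\varepsilon\searrow0$ through regular values. By monotone convergence $h_0\equiv0$, which is incompatible with $\chi'(\rho_1)>0$.
\end{proof}

\subsection{A solution of the linearized equation with one change of sign}
We say that a continuous profile $w$ is \emph{of type $(+,-)$} if there is no pair $\rho<\sigma$ with $w(\rho)<0<w(\sigma)$. This property passes to continuous almost everywhere limits. For $0<R\le1$, let $\kappa_1(R)<\kappa_2(R)\le\cdots$ be the eigenvalues of $\Ds\varphi=\kappa V\varphi$ on the radial functions of $X^s_0(B_R)$.

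\begin{proposition}\label{prop:nodal}
If $\kappa_2(1)\le1$, then there are $R\in(0,1]$ and a radial $\varphi\in X_0^s(B_R)$ such that
\begin{equation}\label{phi}
\Ds\varphi=V\varphi\ \mbox{ in }B_R,\qquad\varphi\mbox{ takes both signs and is of type }(+,-).
\end{equation}
\end{proposition}
\begin{proof}
Rescaling $B_R$ to $B$ replaces $V$ by $V_R(x)=R^{2s}V(Rx)\le CR^{2s}\delta(x)^{-s}$. The map $R\mapsto\delta^{2s}V_R$ is continuous from $[0,1]$ to $L^\infty(B)$. By \eqref{hardy} and the min-max formula, each $\kappa_j$ is continuous on $(0,1]$ and tends to $+\infty$ as $R\to0$. Let $R_2$ be the smallest radius with $\kappa_2(R_2)=1$, and let $R_1$ be the largest radius below $R_2$ with $\kappa_1(R_1)=1$. Then
\begin{equation}\label{between}
\kappa_1(R)<1<\kappa_2(R)\qquad\mbox{for }R_1<R<R_2 .
\end{equation}

Let $\varphi_*$ be an eigenfunction for $\kappa_2(R_2)$. A nonzero function of $H^s(\RR^n)$ cannot vanish on an open set together with its fractional Laplacian \cite[Theorem 1.2]{GSU}. So $\Ds\varphi_*$ has a strict sign on some closed annulus contained in $\{|x|>1\}$. Fix a smooth radial $g\ge0$ such that $\{g>0\}$ is the interior of this annulus. Then
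\begin{equation}\label{nonorth}
\langle g,\varphi_*\rangle\ne0,
\end{equation}
and $k=-\Ds g$ is smooth and positive on $\overline B$. By \eqref{between}, for $R_1<R<R_2$ there is a unique radial $\zeta_R\in X^s_0(B_R)$ with
\begin{equation}\label{zeta}
\Ds\zeta_R-V\zeta_R=-k\quad\mbox{in }B_R .
\end{equation}
The function $y_R=\zeta_R-g$ solves $\Ds y_R=Vy_R$ in $B_R$. It is continuous on $\RR^n$ and smooth in $B_R$. It depends continuously on $R$ in the uniform norm, because $I-G(V_R\,\cdot)$ is invertible on the radial functions of $C(\overline B)$ and is norm continuous in $R\in(R_1,R_2)$.

Let $\varphi_R>0$ be the eigenfunction for $\kappa_1(R)$ with maximum $1$. Testing \eqref{zeta} with it, we find
\begin{equation}\label{test}
(1-\kappa_1(R))\int_{B_R}V\zeta_R\varphi_R\,dx=\int_{B_R}k\varphi_R\,dx>0 .
\end{equation}
In particular $y_R$ is positive somewhere in $B_R$.

\begin{claim}\label{cl1}
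If $y_R(0)>0$, then $y_R$ is of type $(+,-)$.
\end{claim}
Let $Y(x,t)$ be the extension of $y_R$ to the upper half-space given in \cite{CS}. It is radial in $x$, continuous for $t\ge0$, and tends to $0$ at infinity. Let $\mathcal E(Y,W)$ be the form $\iint t^{1-2s}\nabla Y\cdot\nabla W\,dx\,dt$, multiplied by the constant for which
$$
\mathcal E(Y,W)=\langle y_R,w\rangle,\qquad\mathcal E(W,W)\ge\|w\|^2
$$
for every $W$ in the energy space with trace $w$. We regard $Y$ as a function on the closed quadrant $\{(r,t):r=|x|\ge0,\ t\ge0\}$. It is negative on the segment $E=\{g>0\}\times\{0\}$.

Let $D$ be a component of $\{Y\ne0\}$ that does not meet $E$. Then $W=|Y|{\bf 1}_D$ is in the energy space, being the limit of the compactly supported functions $(|Y|-\varepsilon)_+{\bf 1}_D$. Its trace $w$ is radial and belongs to $X_0^s(B_R)$. If $\pm$ is the sign of $Y$ in $D$, then
$$
0<\mathcal E(W,W)=\pm\mathcal E(Y,W)=\pm\int_{B_R}Vy_Rw\,dx=\int_{B_R}Vw^2\,dx .
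$$
Two such components, being disjoint, would give a two-dimensional space of radial functions on which $\|w\|^2\le\int Vw^2$. This is excluded by $\kappa_2(R)>1$. So the positive component containing $(0,0)$ is the only one that misses $E$. As $E$ is connected, both $\{Y>0\}$ and $\{Y<0\}$ are path connected.

Suppose now that $Y(r_1,0)<0<Y(r_2,0)$ with $0<r_1<r_2$. Then $r_2<R$. Take $(r_3,0)\in E$, so that $r_3>r_2$. A path in $\{Y>0\}$ joins $(0,0)$ to $(r_2,0)$, and a path in $\{Y<0\}$ joins $(r_1,0)$ to $(r_3,0)$. Two paths in a closed half-plane with interlaced endpoints on its boundary must meet. This contradiction proves the claim.

\begin{claim}\label{cl2}
If $y_R$ is of type $(+,-)$, then $y_R(0)>0$.
\end{claim}
Let $c=\max_{[0,R^2]}y_R/u>0$, attained at $b<R^2$. We may assume $b>0$. The function $w=cu-y_R$ is nonnegative on $[0,\infty)$, is not identically zero, vanishes at $b$, and satisfies $A_nw=Vw-c\,m(u)$ on $[0,R^2)$. By \eqref{M}, $m(u(b))>0$, and so $f''(u)>0$ on $[0,b]$ by \eqref{mf}. Moreover $y_R\ge0$ on $[0,b]$, because $y_R(b)>0$. Thus
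$$
(A_nw)'-Vw'=f''(u)\,z\,y_R\ge0\quad\mbox{on }[0,b).
$$
Lemma~\ref{lem:cut} a) gives $w(0)\le w(b)=0$, that is, $y_R(0)\ge cu(0)>0$.

\begin{claim}\label{cl3}
The function $y_R$ is of type $(+,-)$ for every $R\in(R_1,R_2)$.
\end{claim}
The set of radii with this property is relatively closed. By Claims~\ref{cl1} and \ref{cl2} it equals $\{R:y_R(0)>0\}$, so it is open. It remains to see that it is not empty. Let $R\searrow R_1$. Since $V$ is bounded near $\overline B_{R_1}$ and $\kappa_1(R)\to1$, \eqref{test} shows that $\|\zeta_R\|_{L^\infty}\to\infty$. By the $C^s$ estimate, along a sequence, $\varphi_R$ and $\zeta_R/\|\zeta_R\|_{L^\infty}$ converge uniformly to eigenfunctions for the simple eigenvalue $\kappa_1(R_1)=1$. These limits are $\varphi_{R_1}$ and $\pm\varphi_{R_1}$, and \eqref{test} forces the plus sign. Hence $y_R(0)>0$ for some $R$, and the claim follows.

\medskip
Finally, let $R\nearrow R_2$. If $\|\zeta_R\|$ stayed bounded along a sequence, a weak limit would solve \eqref{zeta} in $B_{R_2}$, and testing with $\varphi_*$ would contradict \eqref{nonorth}. So $\|\zeta_R\|\to\infty$. Along a sequence, $\zeta_R/\|\zeta_R\|$ converges to some $\varphi$ weakly in $X_0^s(B_{R_2})$, strongly in $L^2(Vdx)$ and almost everywhere. The limit solves $\Ds\varphi=V\varphi$ in $B_{R_2}$, and testing \eqref{zeta} with $\zeta_R$ gives $\int V\varphi^2=1$. It is continuous, and it is of type $(+,-)$ by Claim~\ref{cl3}. It takes both signs because it is orthogonal to $\varphi_{R_2}$ in $L^2(Vdx)$.
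\end{proof}

\subsection{Proof of statement b) of Theorem~\ref{th:key}}
We begin with the radial eigenvalues.

\begin{proposition}\label{prop:radial}
We have $\kappa_2(1)>1$.
\end{proposition}
\begin{proof}
Otherwise, let $R$ and $\varphi$ be as in \eqref{phi}. There is $\rho_0\in(0,R^2)$ with $\varphi\ge0$ on $[0,\rho_0]$ and $\varphi\le0$ on $[\rho_0,\infty)$. Since $|\varphi|\le Cu$, we can define
$$
\alpha=\sup_B\Big(-\frac\varphi u\Big)\in(0,\infty),\qquad w=\varphi+\alpha u\ge0 .
$$
Then
\begin{equation}\label{w}
A_nw=V\varphi+\alpha f(u)=Vw-\alpha\,m(u)\quad\mbox{on }[0,R^2).
\end{equation}

\emph{Step 1: $w$ vanishes at some $b\in(\rho_0,R^2)$.}
It is enough to show that the supremum is attained, which is clear if $R<1$. Let $R=1$ and suppose that $w>0$ in $B$. Take $\eta\in C_0^\infty(B_{1/2})$ with $0\le\eta\le w/2$ and $\eta\not\equiv0$. There is $c>0$ with $\Ds\eta\le-2c$ in $B\setminus B_{1/2}$. By \eqref{w}, $\Ds w\ge-\alpha(p-1)u^p\ge-c$ in $B\setminus B_r$, for some $r\in(1/2,1)$. Choose $\varepsilon\in(0,c)$ with $\varepsilon G1\le w/2$ on $\overline B_r$. The continuous function $w-\eta-\varepsilon G1$ is nonnegative outside $B\setminus\overline B_r$ and has positive fractional Laplacian in this annulus. So it has no negative minimum. Thus $w\ge\varepsilon G1\ge\varepsilon'u$ for some $\varepsilon'>0$, contrary to the definition of $\alpha$.

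By \eqref{M} and \eqref{w}, $m(u(b))>0$. Therefore \eqref{mf} gives
\begin{equation}\label{convexzone}
m(u)>0\quad\mbox{and}\quad f''(u)>0\quad\mbox{on }[0,b].
\end{equation}

\emph{Step 2: $w'\le0$ on $[0,\rho_0]$.}
On $[0,\rho_0)$ we have
$$
\big(A_n(-\varphi)\big)'-V(-\varphi)'=f''(u)\,z\,\varphi\ge0 .
$$
Lemma~\ref{lem:cut} a), applied to $-\varphi$ at the point $\rho_0$, gives $\varphi'\le0$ on $[0,\rho_0]$. Hence $w'=\varphi'-\alpha z\le0$ there.

\emph{Step 3: conclusion.}
Let $a=\chi(\rho_0)$. By \eqref{chi}, $\rho_0+a>0$. By Proposition~\ref{prop:chi} and the choice of $\rho_0$,
\begin{equation}\label{samesign}
(\chi-a)\varphi\ge0\quad\mbox{on }[0,1).
\end{equation}
Note that $(\rho+a)u'=z(\chi-a)-\beta u$ and $2sf'(t)-\beta tf''(t)=S'(t)=qS(t)/t$. So \eqref{w} gives, on $[0,b)$,
\begin{align*}
(T_a+2s)A_nw-V\,T_aw
&=\big[(\rho+a)f''(u)u'+2sf'(u)\big]\varphi+\alpha\big[2sf(u)-\gamma m(u)\big]\\
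&=f''(u)\,z\,(\chi-a)\varphi+S(u)\Big(\alpha+q\,\frac\varphi u\Big)+\alpha(\beta-\gamma)\,m(u).
\end{align*}
The first term is nonnegative by \eqref{convexzone} and \eqref{samesign}. The second is nonnegative because $\varphi/u\ge-\alpha$ and $q\le1$. The third is nonnegative by \eqref{convexzone} and $\beta\ge\gamma$.

At a point where $\rho+a<0$ we have $\rho<\rho_0$, so $T_aw=(\rho+a)w'+\gamma w\ge0$ by Step 2. Lemma~\ref{lem:cut} b) now yields $T_aw\ge0$ on $[0,b]$. Consequently
$$
\big((\rho+a)^\gamma w\big)'=(\rho+a)^{\gamma-1}\,T_aw\ge0\quad\mbox{on }[\rho_0,b].
$$
This is impossible, since $w(\rho_0)=\alpha u(\rho_0)>0$ and $w(b)=0$.
\end{proof}

Statement b) follows from Proposition~\ref{prop:radial} and the next lemma. For $q=1$, results of this kind appear in \cite{FW1}.

\begin{lemma}\label{lem:nonradial}
Every eigenfunction of \eqref{eigen} with $\nu\le1$ is radial.
\end{lemma}
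\begin{proof}
If not, expansion in spherical harmonics gives an eigenfunction of the form $P(x)w(|x|^2)$, with $P$ a homogeneous harmonic polynomial of degree $\ell\ge1$. Since it is smooth in $B$ and lies in $\Cs$, the profile $w$ is smooth on $[0,1)$ and $|w|\le C(1-\rho)^s$. By \eqref{bochner}, $A_{n+2\ell}w=\nu Vw$ on $[0,1)$. On the other hand, \eqref{z}, \eqref{shift0} and induction on $\ell$ give $A_{n+2\ell}z\ge Vz$ on $[0,1)$.

By \eqref{z}, $w/z\to0$ as $\rho\to1$. After a change of sign, $w/z$ has a positive maximum $t$ at some $\bar\rho\in[0,1)$. The function $tz-w$ is nonnegative, is not identically zero and vanishes at $\bar\rho$, while
$$
A_{n+2\ell}(tz-w)(\bar\rho)\ge(1-\nu)\,t\,V(\bar\rho)z(\bar\rho)\ge0 .
$$
This contradicts \eqref{M}.
\end{proof}

\section{The concave case $0<q<1$}\label{sec:concave}
Throughout this section $0<q<1$ and $\lambda>0$. Until Subsection~\ref{sec:compact}, $\Omega$ is an arbitrary smooth bounded domain. We write
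$$
F(t)=\frac{f_\lambda(t)}t=\lambda t^{q-1}+t^{p-1},
$$
which is a strictly convex function of $\log t$. We first recall the method of sub- and supersolutions, as used in \cite{ABC,BCSS}.

\begin{lemma}\label{lem:super}
If $w\in\Cs^+$ and $w\ge Gf_\lambda(w)$, then $(P_\lambda)$ has a solution $u\le w$. Moreover $0<\Lambda<\infty$, and every solution of $(P_\lambda)$ satisfies
\begin{equation}\label{lower}
u\ge(\lambda/\lambda_1)^{\frac1{1-q}}\,\psi_1 .
\end{equation}
\end{lemma}
\begin{proof}
For small $\varepsilon>0$ we have $\varepsilon\psi_1\le w$ and $\varepsilon\psi_1\le Gf_\lambda(\varepsilon\psi_1)$. The iterates of $\varepsilon\psi_1$ under the order preserving map $Gf_\lambda(\cdot)$ increase to a solution below $w$. We may take $w=\varepsilon G1$ if first $\varepsilon$ and then $\lambda$ are chosen small, so $\Lambda>0$. Testing $(P_\lambda)$ with $\psi_1$ gives $\lambda_1\ge\min F\ge\lambda^{(p-1)/(p-q)}$, so $\Lambda<\infty$. Finally, let $t=\inf_\Omega u/\psi_1>0$. As $\psi_1^q\ge\psi_1$, we have $u\ge\lambda t^qG\psi_1=\lambda t^q\psi_1/\lambda_1$. Hence $t\ge\lambda t^q/\lambda_1$, which is \eqref{lower}.
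\end{proof}

\begin{lemma}\label{lem:log}
Let $v$ solve $(P_\lambda)$ and let $u\not\equiv v$ solve $(P_\mu)$, with $\mu\ge\lambda$. If $\varphi_1>0$ is the first eigenfunction of the linearization at $v$, then
\begin{equation}\label{logineq}
\big(\nu_1(v)-1\big)\int_\Omega f_\lambda'(v)\,\varphi_1\,v\log\frac uv\,dx>0 .
\end{equation}
In particular, $\nu_1(v)\ne1$ whenever $\lambda<\Lambda$.
\end{lemma}
\begin{proof}
Let $\Phi(a,b)=b\log(a/b)$ and $\omega=\Phi(u,v)$, with $\omega=0$ outside $\Omega$. The pair $(u,v)$ takes values in a cone $\{b/C\le a\le Cb\}$, on which $\Phi$ is Lipschitz. So $\omega\in X^s_0(\Omega)$. Since $\Phi$ is concave and homogeneous of degree one, for $x\in\Omega$ and $y\in\RR^n$ we have
$$
\omega(y)\le\Phi_a(u(x),v(x))\,u(y)+\Phi_b(u(x),v(x))\,v(y),
$$
with equality for $y=x$. Therefore, pointwise in $\Omega$,
\begin{align*}
\Ds\omega&\ge\frac vu f_\lambda(u)+\Big(\log\frac uv-1\Big)f_\lambda(v)=v\big(F(u)-F(v)\big)+F(v)\omega\\
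&\ge\big(vF'(v)+F(v)\big)\omega=f_\lambda'(v)\,\omega .
\end{align*}
The last inequality is the convexity of $F$ in $\log t$, and it is strict where $u\ne v$. Testing with nonnegative functions of $C_0^\infty(\Omega)$ that converge to $\varphi_1$ in $X^s_0(\Omega)$, we get $\langle\omega,\varphi_1\rangle>\int f_\lambda'(v)\omega\varphi_1$, which is \eqref{logineq}. If $\lambda<\Lambda$, there is a solution $u$ for some $\mu>\lambda$, so $\nu_1(v)\ne1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:extremal}}
Suppose that $u\not\equiv v$ both solve $(P_\Lambda)$. They are not proportional, since for $c\ne1$ the identity $F(ct)=F(t)$ cannot hold on an interval. Put $w=\sqrt{uv}\in\Cs^+$ and $\tau=\sqrt{u/v}$, which lies between two positive constants. Expanding the square, we find for $x\in\Omega$
$$
\Ds w(x)=w(x)\,\frac{F(u(x))+F(v(x))}2+\frac{c_{n,s}}{2\tau(x)}\int_\Omega\frac{\big(\sqrt{u(y)}-\tau(x)\sqrt{v(y)}\big)^2}{|x-y|^{n+2s}}\,dy .
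$$
The first term is at least $f_\Lambda(w(x))$, by the convexity of $F$ in $\log t$. The second is bounded below by a positive constant, because $\Omega$ is bounded and $\sqrt u$ has positive distance in $L^2(\Omega)$ from the multiples of $\sqrt v$. As $w$ is bounded, $\Ds w\ge f_\mu(w)$ in $\Omega$ for some $\mu>\Lambda$. By the maximum principle $w\ge Gf_\mu(w)$. Then Lemma~\ref{lem:super} gives a solution of $(P_\mu)$, contrary to the definition of $\Lambda$. \qed

\subsection{Compactness of the set of solutions}\label{sec:compact}
From here on $\Omega=B$. The convexity in Theorem~\ref{th:key} gives an estimate which holds for critical $p$ as well, and which takes the place of a blow-up analysis.

\begin{lemma}\label{lem:supinf}
Assume \eqref{H}, with $q=1$ and $\lambda=0$ allowed. There is $C=C(n,s,p)$ such that the profile of every solution satisfies
\begin{equation}\label{supinf}
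u(0)\,u(\rho)\le C\rho^{-\beta},\qquad0<\rho<1,\qquad\beta=\frac{2s}{p-1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $G_\rho$ be the Green operator of the ball of radius $\sqrt\rho$. In this ball $u\ge G_\rho f(u)\ge u(\rho)^{p-1}G_\rho u$. Integrating against the first eigenfunction of the same ball gives $u(\rho)^{p-1}\le\lambda_1\rho^{-s}$. Thus the increasing convex function $U=u^{-1/\beta}$ satisfies $U(\rho)\ge c\sqrt\rho$, with $c=\lambda_1^{-1/(2s)}$.

Let $\rho_1=4U(0)^2/c^2$. We claim that $U(\rho)\ge U(0)\rho/\rho_1$ on $(0,1)$. For $\rho\le\rho_1$ this follows from monotonicity. For $\rho>\rho_1$ it follows from convexity and $U(\rho_1)\ge2U(0)$. Hence $U(0)U(\rho)\ge c^2\rho/4$, which is \eqref{supinf}.
\end{proof}

By \eqref{lower} and \eqref{supinf} with $\rho=1/4$, the solutions with $\lambda\ge\lambda_0>0$ are uniformly bounded. The compactness of $G$ and \eqref{lower} then show that
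\begin{equation}\label{compact}
\{(\lambda,u):\ \lambda\ge\lambda_0,\ u\mbox{ solves }(P_\lambda)\}\ \mbox{ is a compact subset of }\RR\times\Cs^+ .
\end{equation}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:count}
Statement $(1)$ and the bounds on $\Lambda$ are contained in the definition of $\Lambda$ and in Lemma~\ref{lem:super}. By \eqref{compact}, $(P_\Lambda)$ has a solution $u_\Lambda$, and it is unique by Theorem~\ref{th:extremal}. This is statement $(2)$. It also follows that all solutions converge to $u_\Lambda$ in $\Cs$ as $\lambda\nearrow\Lambda$.

The solutions are the zeros of the map
\begin{equation}\label{map}
\mathcal F:\RR\times\Cs^+\to\Cs,\qquad\mathcal F(\lambda,u)=u-G(\lambda u^q+u^p).
\end{equation}
This map is smooth, as one sees by writing $u^r=\delta^{sr}(u/\delta^s)^r$ for $r=q,p$. At a solution, $D_u\mathcal F=I-G(V\cdot)$ is Fredholm of index zero, and it is invertible exactly when the solution is nondegenerate.

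For $0<\lambda<\Lambda$ every solution has $\nu_1\ne1$ by Lemma~\ref{lem:log} and $\nu_2>1$ by Theorem~\ref{th:key}, so it is nondegenerate. By the Implicit Function Theorem and \eqref{compact}, the number of solutions is finite and locally constant, hence constant on $(0,\Lambda)$. We compute it near $\Lambda$.

The solution $u_\Lambda$ is degenerate, for otherwise it could be continued beyond $\Lambda$. By Theorem~\ref{th:key} this means that $\nu_1(u_\Lambda)=1$. So the kernel of $D_u\mathcal F(\Lambda,u_\Lambda)$ is spanned by $\varphi_1$, and its range is $\{w:\int V\varphi_1w=0\}$. The negative function $D_\lambda\mathcal F=-G(u_\Lambda^q)$ is not in this range. Therefore $D\mathcal F(\Lambda,u_\Lambda)$ is onto and has a one-dimensional kernel. Near $(\Lambda,u_\Lambda)$ the zeros of $\mathcal F$ thus form a smooth embedded curve $(\lambda(t),u(t))$, $|t|<t_0$, with nonvanishing tangent and with $(\lambda(0),u(0))=(\Lambda,u_\Lambda)$.

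For $t\ne0$, statements $(1)$ and $(2)$ give $\lambda(t)<\Lambda$, so $u(t)$ is nondegenerate. It follows that $\dot\lambda(t)\ne0$, since otherwise $\dot u(t)$ would be a nonzero element of the kernel of $D_u\mathcal F$. Hence $\lambda(t)$ is strictly increasing for $t<0$ and strictly decreasing for $t>0$. For $\lambda<\Lambda$ close to $\Lambda$ all the solutions lie on this curve, so there are exactly two. The same is then true for all $\lambda\in(0,\Lambda)$.

The pointwise minimum $w$ of the two solutions satisfies $w\ge Gf_\lambda(w)$. By Lemma~\ref{lem:super} one of the two lies below $w$. So they are ordered, and strictly so by the positivity of $G$. Call them $u_\lambda<v_\lambda$. Using \eqref{logineq} for this pair in both orders gives
$$
\nu_1(v_\lambda)<1<\nu_1(u_\lambda).
$$
Since $\nu_2(v_\lambda)>1$, the Morse indices of $u_\lambda$ and $v_\lambda$ are $0$ and $1$. Smooth dependence on $\lambda$ comes from the Implicit Function Theorem. \qed

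\section{The linear case $q=1$}\label{sec:linear}
Now let $\Omega=B$, $q=1$ and $0\le\lambda<\lambda_1$. Every solution satisfies
$$
\|u\|^2-\int_BVu^2\,dx=-(p-1)\int_Bu^{p+1}\,dx<0,
$$
so $\nu_1(u)<1$. By Theorem~\ref{th:key} it is nondegenerate and has Morse index $1$. Only uniqueness remains to be proved. The lower bound \eqref{lower} is no longer available, and for this reason we treat subcritical exponents first.

\begin{lemma}\label{lem:bound}
If $p<2^*_s-1$, the solutions of $(P_\lambda)$ are bounded in $L^\infty(B)$ uniformly for $0\le\lambda<\lambda_1$.
\end{lemma}
\begin{proof}
Let $M=u(0)$, which we may assume to be at least $1$. The function $x\mapsto M^{-1}u(M^{-1/\beta}x)$ takes values in $[0,1]$, equals $1$ at the origin, and has fractional Laplacian bounded by $1+\lambda_1$ in $B$. By the interior H\"older estimate, $u\ge M/2$ for $|x|\le cM^{-1/\beta}$, with a fixed $c\in(0,1/4)$. The Green function of $B$ is bounded below by a positive constant on compact subsets of $B\times B$. So, for $|x|=1/2$,
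$$
u(x)\ge c_1\int_{B_{1/4}}u^p\,dy\ge c_2M^{p-n/\beta}.
$$
Then \eqref{supinf} gives $M^{p+1-n/\beta}\le C$, and the exponent is positive because $p<2^*_s-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:linear}}
Suppose first that $p<2^*_s-1$. Testing the equation with $\psi_1$ gives
\begin{equation}\label{psi}
\int_Bu^p\psi_1\,dx=(\lambda_1-\lambda)\int_Bu\psi_1\,dx,
\end{equation}
and in particular $u(0)^{p-1}\ge\lambda_1-\lambda$. Together with Lemma~\ref{lem:bound}, this shows that the solutions with $\lambda$ in a compact subset of $[0,\lambda_1)$ form a compact subset of $\Cs^+$. They are all nondegenerate. As in Subsection~\ref{sec:count}, their number does not depend on $\lambda\in[0,\lambda_1)$.

Assume that this number is at least two, and take distinct solutions $u_k$, $v_k$ of $(P_{\mu_k})$ with $\mu_k\nearrow\lambda_1$. By Lemma~\ref{lem:bound}, the compactness of $G$ and \eqref{psi}, both tend to zero uniformly. Hence $d_k=(u_k-v_k)/\|u_k-v_k\|_{L^\infty}$ solves $\Ds d_k=a_kd_k$ in $B$, with $a_k\to\lambda_1$ uniformly. A subsequence converges in $\Cs$ to $\pm\psi_1$, so $u_k$ and $v_k$ are strictly ordered for some $k$. But testing the equation of each with the other gives
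$$
\int_Bu_kv_k\big(u_k^{p-1}-v_k^{p-1}\big)\,dx=0,
$$
a contradiction. This proves uniqueness for $p<2^*_s-1$.

Finally, let $p=2^*_s-1$. The map \eqref{map} and its derivative with respect to $u$ are continuous in $(p,u)$. Two distinct solutions of $(P_\lambda)$ would both be nondegenerate. By the Implicit Function Theorem they would give two distinct solutions for the same $\lambda$ and a slightly smaller $p$, which we have just excluded. \qed

\begin{remark}
In the radial arguments of Section~\ref{sec:linearized} the upper bound on $p$ enters only through $\beta\ge\gamma$, and this is why the critical exponent needs no separate treatment. The condition $q\le1$ is essential in Step 3 of Proposition~\ref{prop:radial}. We obtain no upper bound on the number of solutions in the convex case $q>1$ of \cite[Theorem 1.2]{BCSS}, nor for $\lambda<\Lambda$ in domains other than balls.
\end{remark}

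\end{document}
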